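\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fv}{\mathfrak v}
\newcommand{\OG}{\mathrm O}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\intf}[1]{\langle #1\rangle}

\begin{document}

\title[Abelian quotients of arithmetic hyperbolic groups]
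{Abelian quotients of arithmetic hyperbolic groups\\ of large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for large $n$, every congruence arithmetic group of simplest type acting on hyperbolic $n$-space maps onto an elementary abelian $2$-group of rank at least $n/50$. Hence its number of generators tends to infinity with $n$. In particular, the abelianizations of the groups $\OG(n,1;\Z)$ are unbounded, and these groups do not satisfy homological stability.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete group of isometries of the hyperbolic space $\Hy^n$ with finite covolume. We put
\[
r_2(\Gamma):=\dim\Hom(\Gamma,\Z/2).
\]
Every generating set of $\Gamma$ has at least $r_2(\Gamma)$ elements. Suppose that $\Gamma$ is \emph{arithmetic of simplest type}, that is, commensurable with the group of units of a quadratic form over a totally real number field $k$. All arithmetic groups in even dimensions, and all non-cocompact arithmetic groups, are of this type (see~\cite{VS}).

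The basic example is the group $\OG(n,1;\Z)$ of the form $x_1^2+\dots+x_n^2-x_0^2$. It was determined by Vinberg~\cite{Vinberg} and Vinberg--Kaplinskaja~\cite{VK} for $n\le 19$, and by Borcherds~\cite{Borcherds} for $20\le n\le 23$. Wall~\cite{Wall} showed that the abelianization of $\OG(p,q;\Z)$ has bounded order when $p,q\ge 3$. Whether this remains true for $q=1$ seems to have been open. A more general question, which to our knowledge is due to Kapovich, asks whether the number of generators of $\Gamma$ must tend to infinity with $n$. See~\cite{Kapovich} for this circle of problems, and Gelander~\cite{Gelander} for an upper bound in terms of the covolume.

The known lower bounds concern deep subgroups of a fixed group. Millson~\cite{Millson} found non-separating geodesic hypersurfaces in suitable congruence covers, and Xue~\cite{Xue} and Lubotzky~\cite{Lubotzky} obtained large first Betti numbers and free quotients from such hypersurfaces. These arguments need hypersurfaces that are two-sided, and they give no information on a group as large as $\OG(n,1;\Z)$.

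In this paper, we answer the question for all congruence groups of simplest type. These include the maximal groups of every commensurability class~\cite{ABSW}.

\begin{theorem}\label{thm:main}
There exists an absolute constant $n_0$ with the following property. Let $\Gamma$ be a congruence arithmetic group of simplest type acting on $\Hy^n$, where $n\ge n_0$. Then
\[
r_2(\Gamma)\ge n/50 .
\]
If $n$ is even, we also have $r_2(\Gamma)\ge (n/200)^{[k:\Q]}$.
\end{theorem}

\begin{theorem}\label{thm:finite}
For each $r$, the congruence arithmetic groups of simplest type with $r_2(\Gamma)\le r$, in all dimensions $n\ge n_0$ together, belong to finitely many commensurability classes up to conjugation. The same therefore holds for those generated by $r$ elements.
\end{theorem}

\begin{corollary}\label{cor:On1}
For $n\ge n_0$, the group $\OG(n,1;\Z)$ maps onto $(\Z/2)^{\lceil n/50\rceil}$. In particular, the map
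\[
H_1(\OG(n,1;\Z),\Z)\to H_1(\OG(n+1,1;\Z),\Z)
\]
fails to be surjective for infinitely many $n$.
\end{corollary}

\begin{remark}
By Freedman~\cite{Freedman} and Quinn~\cite{Quinn}, the group $\OG(n,1;\Z)$ is the topological mapping class group of the complex projective plane blown up at $n$ points. Thus homological stability under blowing up fails for these groups already in degree one.
\end{remark}

\begin{remark}
We use the congruence condition only through a weak lower bound for the first eigenvalue of the Laplacian (Theorem~\ref{thm:general}). We do not answer the question on generators for arbitrary non-congruence groups, nor for groups that are not of simplest type. The constant $n_0$ is effective, and we have not tried to make it small.
\end{remark}

Our homomorphisms count, modulo $2$, the hyperplanes of a $\Gamma$-orbit that separate a point from its image. If a sum of such homomorphisms vanishes, then the corresponding hyperplanes cut $\Gamma\backslash\Hy^n$ into two parts like a chessboard. We show that hyperplanes orthogonal to vectors of norm up to about $n/25$ are far from each other at most of their points, even when they intersect. A chessboard colouring then produces a very small eigenvalue.

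The scarcity of short vectors, deduced from Siegel's formula, is the principle behind the theorem of Conway and Thompson~\cite[Chapter II, \S9]{MH}. Spectral gaps were related to the number of generators by Lackenby~\cite{Lackenby}, and were applied to arithmetic reflection groups in~\cite{ABSW}.

The plan is as follows. Section~\ref{sec:prelim} fixes notation and states the results that we quote. In Section~\ref{sec:sparse}, we give a criterion for a family of hyperplanes to define a non-zero homomorphism. In Section~\ref{sec:short}, we construct hyperplanes from short vectors and estimate how they meet. The theorems are proved in Section~\ref{sec:proof}. In Section~\ref{sec:unimodular}, we write down the homomorphisms for unimodular lattices.

\section{Preliminaries}\label{sec:prelim}

We assume throughout that $n\ge 25$.

\subsection{Lattices}
Let $k$ be a totally real field of degree $d$, with ring of integers $\OO$, discriminant $D$, norm $\Nm$, and real embeddings $\sigma_1,\dots,\sigma_d$. Let $V$ be a $k$-vector space of dimension $n+1$ with a symmetric bilinear form $\intf{\ ,\ }$ that is of signature $(n,1)$ at $\sigma_1$ and positive definite at $\sigma_2,\dots,\sigma_d$.

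A \emph{lattice} is a finitely generated $\OO$-submodule of full rank in $V$, or in a non-degenerate subspace of $V$. Its \emph{covolume} is computed with the Lebesgue measures given by orthonormal bases at the real places. A fractional ideal $\fn$ has covolume $\sqrt D\,\Nm\fn$ in $\R^d$. If $L\subset V$ is a lattice with $\intf{L,L}\subset\fn$, then its volume ideal is $\fn^{n+1}\fv$ for an integral ideal $\fv$, and
\begin{equation}\label{eq:covol}
\covol L=(D\Nm\fn)^{(n+1)/2}(\Nm\fv)^{1/2}.
\end{equation}

Let $\fp$ be a prime of $\OO$. An \emph{$\fn_\fp$-plane} is a module $\OO_\fp e\oplus\OO_\fp f$ such that $e$ and $f$ are isotropic and $\intf{e,f}$ generates $\fn_\fp$. Every $\fn_\fp$-modular lattice of rank at least $5$ has an $\fn_\fp$-plane as an orthogonal summand~\cite[92:1 and 93:18]{OMeara}.

\begin{theorem}[Chalk~\cite{Chalk}]\label{thm:chalk}
A discrete subgroup of $\R^d$ of covolume $\Delta$ contains a point whose coordinates are positive and have product at most $\Delta$. In particular, every fractional ideal $\fn$ contains a totally positive element $m_0$ with $\Nm m_0\le\sqrt D\,\Nm\fn$.
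\end{theorem}

\subsection{Arithmetic groups}
We realize $\Hy^n$ as a sheet of $\intf{x,x}=-1$ in $V\otimes_{\sigma_1}\R$. Similitudes of $V$ act on $\Hy^n$ through their action on lines. Fix a lattice $L^0\subset V$. A group $\Gamma$ of isometries is \emph{arithmetic of simplest type} if, for some $V$ and after a conjugation, it is commensurable with the image of $\OG(L^0)$. It is a \emph{congruence group} if it contains the image of a principal congruence subgroup.

Every element of $\Gamma$ is represented by a similitude $g$ of $V$. Indeed, it normalizes the $k$-algebra $\operatorname{End}(V)$, which is spanned by any subgroup of finite index in $\OG(L^0)$, so the Skolem--Noether theorem applies. The multiplier $\mu(g)$ defines a homomorphism $\Gamma\to k^\times/k^{\times2}$, whose kernel we denote by $\Gamma_1$. Then $\Gamma_1$ is represented by isometries of $V$, and
\[
\Gamma/\Gamma_1\cong(\Z/2)^\rho
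\]
for some $\rho\ge0$. If $n$ is even, then $\rho=0$, because $\mu(g)^{n+1}=(\det g)^2$.

Let $\lambda_1(\Gamma)$ be the infimum of $\int|\nabla f|^2/\int f^2$ over non-zero bounded Lipschitz functions $f$ on $\Gamma\backslash\Hy^n$ with $\int f=0$.

\begin{theorem}[Burger--Sarnak~\cite{BS}]\label{thm:BS}
If $\Gamma$ is a congruence arithmetic group of simplest type, then $\lambda_1(\Gamma)\ge(2n-3)/4$.
\end{theorem}

\subsection{Siegel's formula}
Let $v\in V$ be a vector with $\intf{v,v}$ totally positive. We put $U:=v^\perp\subset V$, and denote by $H_v$ the hyperplane of $\Hy^n$ orthogonal to $v$. The $\Gamma$-orbit of $H_v$ is locally finite, and the stabilizer of $H_v$ acts on $H_v$ with finite covolume~\cite{BHC}. A non-negative function on $H_v$ that is invariant under an arithmetic subgroup of $\OG(U)$ therefore has a \emph{mean value}, which does not depend on the subgroup.

Let $\Lambda'\subset U$ be a coset of a lattice $\Lambda\subset U$, and let $T\in k$ and $c>0$. For $y\in H_v$, we put
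\[
\Omega_y:=\{\,x\in U\otimes_\Q\R \mid \intf{x,x}=T,\ |\intf{x_{\sigma_1},y}|\le c\,\}.
\]
Let $A$ be the volume of $\Omega_y$ for the Leray measure, that is, for the Lebesgue measure divided by $d\intf{x,x}$. Let $\fn$ be a fractional ideal. We denote by $\beta_\fp$ the Leray measure of the fibre $\intf{x,x}=T$ in $\Lambda'_\fp$, where the Haar measures on $U_\fp$ and $k_\fp$ give mass $1$ to $\Lambda_\fp$ and $\fn_\fp$.

\begin{theorem}[Siegel, Weil~\cite{Weil1,Weil2}]\label{thm:siegel}
The mean value over $y\in H_v$ of the number of non-zero vectors in $\Lambda'\cap\Omega_y$ is
\[
\frac{\covol\fn}{\covol\Lambda}\cdot A\cdot\prod_\fp\beta_\fp .
\]
\end{theorem}

This is the adelic mean value formula for $\mathrm{Spin}(U)$, combined with strong approximation. It includes the case $T=0$, since $\dim U\ge5$.

\subsection{Families of hyperplanes}
By a \emph{family} we mean a non-empty locally finite set $\HH$ of hyperplanes of $\Hy^n$ that consists of finitely many $\Gamma$-orbits, such that each stabilizer acts on its hyperplane with finite covolume.

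Choose a point $x_0$ on no member of $\HH$. Let $\chi_\HH(\gamma)\in\Z/2$ be the number of members separating $x_0$ from $\gamma x_0$. A hyperplane separates an even number of the three pairs formed by three points. Hence $\chi_\HH\colon\Gamma\to\Z/2$ is a homomorphism, and it does not depend on $x_0$. It is additive for disjoint unions of families.

Consider the pairs $(y,u)$, where $u$ is a unit normal vector of a member $H$ of $\HH$ and $y\in H$. The group $\Gamma$ acts on them freely outside a null set. Let $\Sigma$ be the quotient, and $a(\HH)$ its area. We put
\[
x(y,u,t):=y\cosh t+u\sinh t,\qquad S(w):=\int_0^w\cosh^{n-1}t\,dt .
\]
Let $F(x)$ be the number of members of $\HH$ at distance at most $w$ from $x$. For every $\Gamma$-invariant function $g\ge0$, we have
\begin{equation}\label{eq:fermi}
\int_{\Gamma\backslash\Hy^n}Fg=\int_\Sigma\int_0^w g(x(y,u,t))\cosh^{n-1}t\,dt\,dy .
\end{equation}

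Let $\nu_s(y,u)$ be the number of members $H'\ne H$ with $\sinh\dist(y,H')\le s$, and let $\bar\nu_s(\HH)$ be the mean of $\nu_s$ over $\Sigma$. This mean is unchanged when $\Gamma$ is replaced by a subgroup of finite index. We will use the values
\[
s_0:=1/25,\qquad s_1:=\sinh(1/2),
\]
which satisfy $s_0<s_1<1$.

\section{Sparse families of hyperplanes}\label{sec:sparse}

We say that a family $\HH$ is \emph{sparse} if $\bar\nu_{s_0}(\HH)\le1/2$.

\subsection{A criterion}
We define $\delta>0$ by $\sinh2\delta=s_0$, and put
\[
\eta_n:=\frac{64}{\delta^2}\left(\frac{\cosh(\delta/2)}{\cosh(3\delta/4)}\right)^{n-1}.
\]
Note that $\eta_n$ tends to $0$ exponentially.

\begin{proposition}\label{prop:criterion}
If $\HH$ is sparse and $\chi_\HH=0$, then $\lambda_1(\Gamma)\le\eta_n$.
\end{proposition}

\begin{proof}
Let $Z$ be the union of the members of $\HH$, and put $a:=a(\HH)$. We colour a point outside $Z$ by the parity of the number of members that separate it from $x_0$. Since $\chi_\HH=0$, the colouring is $\Gamma$-invariant. Let $C$ be a colour class that occupies at most half of the volume of $\Gamma\backslash\Hy^n$. We put
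\[
f(x):=\min(\dist(x,Z),\delta/2)\quad\text{for } x\in C,
\]
and $f:=0$ elsewhere. This function is $1$-Lipschitz. Applying~\eqref{eq:fermi} with $w=\delta/2$ and $g=1$, we obtain
\[
\int|\nabla f|^2\le aS(\delta/2)\le \frac{a\delta}{2}\cosh^{n-1}(\delta/2).
\]

Let $\Sigma_0\subset\Sigma$ be the set where $\nu_{s_0}=0$. Its area is at least $a/2$, and it is invariant under $u\mapsto-u$. Suppose that $(y,u)\in\Sigma_0$ and $0<t\le\delta$. The point $x(y,u,t)$ is at distance $t$ from $H$, and at distance greater than $\delta$ from every other member. Hence it determines $(y,u,t)$. Moreover, the points $x(y,u,t)$ and $x(y,-u,t)$ are separated only by $H$, so exactly one of them lies in $C$. Using the range $3\delta/4\le t\le\delta$, we get
\[
\int f^2\ge\Bigl(\frac\delta2\Bigr)^2\cdot\frac a4\cdot\frac\delta4\cdot\cosh^{n-1}(3\delta/4).
\]
Let $\bar f$ be the mean of $f$. Since $f$ vanishes on at least half of the volume, the Cauchy--Schwarz inequality gives $\int(f-\bar f)^2\ge\frac12\int f^2$. Therefore the Rayleigh quotient of $f-\bar f$ is at most $\eta_n$.
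\end{proof}

\subsection{Unions of families}
The next result controls a union of families without any information on their relative position. It serves to pass from $\Gamma_1$ to $\Gamma$. We put
\[
\theta:=\frac{1+s_0^2}{1+1/25}=\frac{1.0016}{1.04},\qquad\text{so that}\qquad \theta^{25}<2/5 .
\]

\begin{proposition}\label{prop:union}
Let $\HH$ be the disjoint union of families $\HH_1,\dots,\HH_P$ such that $\bar\nu_{s_1}(\HH_i)\le1$ for all $i$. Then
\[
\bar\nu_{s_0}(\HH)\le4P\,\theta^{(n-3)/2}.
\]
\end{proposition}

\begin{proof}
We put $w:=1/4$ and $\tau:=\tanh w$. Then $\tau-s_0>1/5$.

First we show that $\bar\nu_\tau(\HH)\le4P$. Let $F_i(x)$ be the number of members of $\HH_i$ within distance $w$ of $x$, and let $F:=\sum F_i$. For $0\le t\le w$, a hyperplane within distance $w$ of $x(y,u,t)$ is within distance $1/2$ of $y$. Hence~\eqref{eq:fermi} for $\HH_i$ gives $\int F_i^2\le2a(\HH_i)S(w)$. It follows that
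\begin{equation}\label{eq:second}
\int F^2\le P\sum_i\int F_i^2\le2P\,a(\HH)S(w).
\end{equation}

Let $(y,u)\in\Sigma$, and let $H'\in\HH$ have a unit normal $u'$. We put
\[
p:=|\intf{y,u'}|=\sinh\dist(y,H'),\qquad \kappa:=1-\intf{u,u'}^2 .
\]
The projection of $u'$ to $u^\perp$ has norm $\kappa$, so $\kappa\ge-p^2$. In particular, $|\intf{u,u'}|\le1+p$. Suppose that $p\le\tau$ and $0\le t\le w$. Then
\[
-\sinh t\le p\cosh t-|\intf{u,u'}|\sinh t\le\sinh w .
\]
The middle term equals $\pm\intf{x,u'}$ for one of the two points $x=x(y,\pm u,t)$. Hence $H'$ is within distance $w$ of that point. This proves
\[
F(x(y,u,t))+F(x(y,-u,t))\ge\nu_\tau(y,u).
\]
By~\eqref{eq:fermi}, we obtain $\int F^2\ge\frac12\bar\nu_\tau(\HH)\,a(\HH)S(w)$. Comparison with~\eqref{eq:second} gives $\bar\nu_\tau(\HH)\le4P$.

Next we compare $\bar\nu_{s_0}$ with $\bar\nu_\tau$. The integral $\int_\Sigma\nu_s$ is a sum over the $\Gamma$-orbits of pairs $(u,H')$ with $H'\ne H$. The term of such a pair is the area of $\{y\in H\mid p(y)\le s\}$ modulo the stabilizer of the pair. The level sets of $p$ in $H\cong\Hy^{n-1}$ are equidistant hypersurfaces, horospheres or spheres, according as $\kappa$ is positive, zero or negative. In terms of a normal arc length $\ell$, we have respectively
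\[
p=\sqrt\kappa\,\sinh\ell,\qquad p=e^{\ell},\qquad p=\sqrt{-\kappa}\,\cosh\ell ,
\]
and the normal flow multiplies areas of level sets in proportion to $\cosh^{n-2}\ell$, $e^{(n-2)\ell}$ and $\sinh^{n-2}\ell$. This flow commutes with the stabilizer. In all cases, the term is thus a constant multiple of
\[
I(s):=\int_0^s(p^2+\kappa)_+^{(n-3)/2}\,dp ,
\]
where $(\ )_+$ denotes the positive part. We have
\[
I(s_0)\le s_0\,(s_0^2+\kappa)_+^{(n-3)/2},\qquad I(\tau)\ge s_0\,(1/25+\kappa)_+^{(n-3)/2}.
\]
Since $\kappa\le1$, these inequalities imply $I(s_0)\le\theta^{(n-3)/2}I(\tau)$. Summing over the pairs completes the proof.
\end{proof}

\section{Hyperplanes defined by short vectors}\label{sec:short}

In this section, $\Gamma$ is an arbitrary arithmetic group of simplest type.

\subsection{An invariant lattice}
A \emph{norm} on $V_\fp$ is a function $\alpha\colon V_\fp\to\R\cup\{\infty\}$, finite outside $0$, such that
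\[
\alpha(cx)=\ord_\fp c+\alpha(x),\qquad \alpha(x+y)\ge\min(\alpha(x),\alpha(y)).
\]
A basis $(e_i)$ \emph{splits} $\alpha$ if $\alpha(\sum c_ie_i)=\min\alpha(c_ie_i)$. By Goldman--Iwahori~\cite{GI}, any two norms $\alpha,\alpha'$ are split by a common basis. Their \emph{midpoint} is the norm that is split by this basis and takes the averaged values on it. It is the least norm $\ge(\alpha+\alpha')/2$, so it does not depend on the basis.

The \emph{dual} of $\alpha$ is $\alpha^*(x):=\inf_{y\ne0}(\ord_\fp\intf{x,y}-\alpha(y))$. It is split by the dual basis, with $\alpha^*(e_i^*)=-\alpha(e_i)$. Hence duality is an involution that preserves midpoints. A similitude $g$ acts on norms by
\[
(g\alpha)(x):=\alpha(g^{-1}x)+\tfrac12\ord_\fp\mu(g).
\]
This action commutes with duality, and scalars act trivially.

\begin{lemma}\label{lem:lattice}
There exist $\Gamma$-invariant norms $\alpha_\fp$, a lattice $L\subset V$, and an ideal $\fn\supset\intf{L,L}$ such that the following hold for every $\fp$.
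\begin{enumerate}
\item The lattice $L_\fp$ is either $\{\alpha_\fp\ge0\}$ or $\{\alpha_\fp>0\}$. In particular, $\Gamma_1$ preserves $L$.
\item The lattice $L_\fp$ has an orthogonal summand that is the orthogonal sum of five $\fn_\fp$-planes.
\end{enumerate}
\end{lemma}

\begin{proof}
The integer-valued norm with unit ball $L^0_\fp$ has a finite $\Gamma$-orbit. The pointwise minimum of this orbit is a $\Gamma$-invariant norm. Let $\alpha_\fp$ be the midpoint of this minimum and its dual. Then $\alpha_\fp$ is invariant and self-dual. For almost all $\fp$, the lattice $L^0_\fp$ is unimodular and $\alpha_\fp$ is its norm.

Put $M:=\{\alpha_\fp\ge0\}$. A splitting basis with values in $[0,1)$ shows that the dual lattice of $M$ is $M^\vee=\{\alpha_\fp>-1\}$. Hence $\fp M^\vee\subset M\subset M^\vee$. A Jordan decomposition therefore has the form $M=M_0\perp M_1$, where $M_0$ is unimodular and $M_1$ is $\fp$-modular.

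If $M_0$ has rank at least $(n+1)/2$, we put $L_\fp:=M$ and $\fn_\fp:=\OO_\fp$. Otherwise, we put $L_\fp:=\fp M^\vee=\fp M_0\perp M_1$ and $\fn_\fp:=\fp\OO_\fp$. In both cases $L_\fp$ has an $\fn_\fp$-modular summand of rank at least $13$, from which we split off five planes. Since $L_\fp=L^0_\fp$ and $\fn_\fp=\OO_\fp$ for almost all $\fp$, these data define $L$ and $\fn$.
\end{proof}

We fix $L$ and $\fn$, and define $\fv$ as in~\eqref{eq:covol}.

\subsection{Distinct orbits}

\begin{lemma}\label{lem:orbits}
Let $\MM$ be a finite set of totally positive elements of $\fn$ that generate distinct ideals. Then there exist vectors $v_m\in L$, for $m\in\MM$, such that
\[
\intf{v_m,v_m}=2m,\qquad \intf{v_m,L}=\fn,
\]
and such that the hyperplanes $H_{v_m}$ lie in distinct $\Gamma$-orbits.
\end{lemma}

\begin{proof}
For each $\fp$, choose an $\fn_\fp$-plane $\OO_\fp e_\fp\oplus\OO_\fp f_\fp$ in $L_\fp$, labelled so that $\alpha_\fp(e_\fp)\le\alpha_\fp(f_\fp)$. The vector
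\[
v_{m,\fp}:=e_\fp+\frac{m}{\intf{e_\fp,f_\fp}}\,f_\fp\in L_\fp
\]
has norm $2m$. Let $\mathcal S$ be the set of primes that divide $2m\fn^{-1}$ for some $m\in\MM$. By the Hasse--Minkowski theorem and strong approximation on an indefinite quadric~\cite[\S104]{OMeara}, there exists $v_m\in L$ of norm $2m$ with $v_m\equiv v_{m,\fp}\bmod\fp L_\fp$ for all $\fp\in\mathcal S$. The ideal $\fn_\fp$ is generated by $\intf{v_m,f_\fp}$ if $\fp\in\mathcal S$, and by $2m$ otherwise. Hence $\intf{v_m,L}=\fn$.

The number
\[
h_\fp(v):=\ord_\fp\intf{v,v}-2\alpha_\fp(v)
\]
depends only on the $\Gamma$-orbit of the line $kv$. Let $m,m'\in\MM$ be distinct. After exchanging them if necessary, there is a prime $\fp$ with $\ord_\fp m>\ord_\fp m'$. Then $\fp\in\mathcal S$ and $v_m\equiv e_\fp\bmod\fp L_\fp$. By Lemma~\ref{lem:lattice}(1), all values of $\alpha_\fp$ on $\fp L_\fp$ exceed $\alpha_\fp(e_\fp)$. Therefore
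\[
\alpha_\fp(v_m)=\alpha_\fp(e_\fp)\le\alpha_\fp(v_{m'}),
\]
and $h_\fp(v_m)>h_\fp(v_{m'})$.
\end{proof}

\subsection{The hyperplanes near a given hyperplane}
For a totally positive element $m\in\fn$, we put
\[
E(m):=B_n^{\,d}\left(\frac{\Nm m}{D\Nm\fn}\right)^{(n-1)/2}(\Nm\fv)^{-1/2},
\qquad
B_n:=24n\left(\frac{44}{n-1}\right)^{(n-1)/2}.
\]

\begin{proposition}\label{prop:mean}
Let $m,m'\in\fn$ be totally positive, and let $v\in L$ satisfy $\intf{v,v}=2m$ and $\intf{v,L}=\fn$. For $y\in H_v$, let $R(y)$ be the number of vectors $v'\in L\setminus kv$ with
\[
\intf{v',v'}=2m',\qquad \sinh\dist(y,H_{v'})\le s_1 .
\]
Then the mean value of $R$ is at most $E(m')$.
\end{proposition}

\begin{proof}
We sort the vectors $v'$ by the value $z:=\intf{v,v'}\in\fn$, and project them to $U=v^\perp$. For fixed $z$, the projection is injective. The images are non-zero vectors of norm
\[
T=2m'-z^2/(2m)
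\]
in a coset $\Lambda'$ of $\Lambda:=L\cap U$. They lie in $\Omega_y$ for $c=s_1\sqrt{2\sigma_1(m')}$. We estimate the number of values $z$ and the three factors in Theorem~\ref{thm:siegel}.

\emph{The values of $z$.} We have $\sigma_i(T)\ge0$ for $i>1$, and $\sigma_1(T)\ge-c^2$. Hence $z$ lies in a box in $\R^d$ of volume $b:=4^d\cosh(1/2)\,\Nm(mm')^{1/2}$. Cut this box into $\lfloor b/\Nm\fn\rfloor+1$ equal boxes. Each of them contains at most one element of $\fn$, because a non-zero element of $\fn$ has absolute norm at least $\Nm\fn$. Thus the number of values is at most
\begin{equation}\label{eq:z}
3\cdot4^d\,\Nm(mm')^{1/2}/\Nm\fn .
\end{equation}

\emph{The covolumes.} The projection of $L$ to $kv$ has covolume $\covol\fn/\Nm(2m)^{1/2}$. The product of this number and $\covol\Lambda$ is $\covol L$. Therefore
\begin{equation}\label{eq:Lambda}
\frac{\covol\fn}{\covol\Lambda}=\frac{D(\Nm\fn)^2}{\Nm(2m)^{1/2}\covol L}.
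\end{equation}

\emph{The finite places.} The group $\mathrm{GL}_5(\OO_\fp)$ acts by isometries on the sum of the five planes of Lemma~\ref{lem:lattice}, through the standard representation and its dual. So we may assume that the component of $v$ in this sum lies in the first two planes. Then $\Lambda'_\fp$ is the orthogonal product of the other three planes and a coset in their complement. On these three planes, the norm is a generator of $2\fn_\fp$ times $\sum_{i=1}^3\xi_i\zeta_i$.

Put $q:=\Nm\fp$. The coordinates $\xi_1,\xi_2,\xi_3$ generate $\fp^j$ with probability at most $q^{-3j}$. In that event, $\sum\xi_i\zeta_i$ is uniformly distributed on $\fp^j\OO_\fp$. Its density is therefore at most $\sum_{j\ge0}q^{-2j}$ everywhere. By Fubini's theorem, $\beta_\fp\le|2|_\fp^{-1}(1-q^{-2})^{-1}$. Hence
\begin{equation}\label{eq:beta}
\prod_\fp\beta_\fp\le2^d\zeta_k(2)\le2^d\zeta(2)^d\le4^d .
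\end{equation}

\emph{The real places.} Let $\omega_j$ be the area of the unit sphere in $\R^j$. The sphere $|x|^2=t$ in $\R^j$ has Leray measure $\frac12\omega_jt^{(j-2)/2}$. Hence a place $\sigma_i$ with $i>1$ contributes at most $\frac12\omega_n\sigma_i(2m')^{(n-2)/2}$ to $A$. The place $\sigma_1$ contributes
\[
\int_{-c}^{c}\frac{\omega_{n-1}}2\,(\sigma_1(T)+t^2)_+^{(n-3)/2}\,dt
\le s_1\,\omega_{n-1}\cosh^{n-3}(1/2)\,\sigma_1(2m')^{(n-2)/2}.
\]
Since $s_1<1$ and $\omega_n\le2\omega_{n-1}$, we obtain
\begin{equation}\label{eq:A}
A\le\omega_{n-1}^{\,d}\cosh^{n-3}(1/2)\,\Nm(2m')^{(n-2)/2}.
\end{equation}

We multiply \eqref{eq:z}--\eqref{eq:A} and use~\eqref{eq:covol}. The mean value of $R$ is at most
\[
3\cdot8^d\,\omega_{n-1}^{\,d}\cosh^{n-3}(1/2)\left(\frac{\Nm(2m')}{D\Nm\fn}\right)^{(n-1)/2}(\Nm\fv)^{-1/2}.
\]
This is at most $E(m')$, because $\omega_j\le j(2\pi e/j)^{j/2}$ and $4\pi e\cosh^2(1/2)<44$.
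\end{proof}

\begin{corollary}\label{cor:independent}
Suppose that $\Gamma=\Gamma_1$ and $\lambda_1(\Gamma)>\eta_n$. Let $\MM$ be as in Lemma~\ref{lem:orbits}. If $\sum_{m\in\MM}E(m)\le1/2$, then $r_2(\Gamma)\ge|\MM|$.
\end{corollary}

\begin{proof}
Let $\HH_m$ be the orbit of $H_{v_m}$. These families are disjoint, and every member of $\HH_m$ is defined by a vector of $L$ of norm $2m$. By Proposition~\ref{prop:mean}, the union of any non-empty set of them is sparse. By Proposition~\ref{prop:criterion}, no non-empty sum of the $\chi_{\HH_m}$ vanishes.
\end{proof}

\section{Lower bounds for the abelianization}\label{sec:proof}

\subsection{Main result}
For large $n$ we have $\eta_n<(2n-3)/4$. Hence Theorem~\ref{thm:main} follows from Theorem~\ref{thm:BS} and the next statement.

\begin{theorem}\label{thm:general}
There exists an absolute constant $n_0$ with the following property. Let $\Gamma$ be an arithmetic group of simplest type acting on $\Hy^n$, with $n\ge n_0$ and $\lambda_1(\Gamma)>\eta_n$. Then $r_2(\Gamma)\ge n/50$. If $\Gamma=\Gamma_1$, then also $r_2(\Gamma)\ge(n/200)^d$.
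\end{theorem}

\begin{proof}
Every condition of the form ``$n$ is large'' below is independent of $k$, $V$ and $\Gamma$. Let $m_0\in\fn$ be as in Theorem~\ref{thm:chalk}. If $a\in\OO$ is totally positive and $\Nm a\le(n/49)^d\sqrt D$, then
\begin{equation}\label{eq:eps}
E(am_0)\le\varepsilon_n^{\,d},\qquad\text{where}\quad
\varepsilon_n:=24n\left(\frac{44\,n}{49\,(n-1)}\right)^{(n-1)/2}.
\end{equation}
For large $n$, we have $n\varepsilon_n\le1/2$.

We prove the first assertion. If $\rho\ge n/50$, it follows from $\Gamma/\Gamma_1\cong(\Z/2)^\rho$. Suppose that $\rho<n/50$. We put $J:=\lceil n/50\rceil$, which is at most $n/49$ for large $n$. Lemma~\ref{lem:orbits}, applied to $\{m_0,2m_0,\dots,Jm_0\}$, gives $J$ distinct $\Gamma$-orbits $\HH_1,\dots,\HH_J$.

By Proposition~\ref{prop:mean} and~\eqref{eq:eps}, the $\Gamma_1$-orbit of $H_{v_{jm_0}}$ satisfies $\bar\nu_{s_1}\le1$. Since $\Gamma_1$ is normal in $\Gamma$, the family $\HH_j$ is a disjoint union of at most $2^\rho$ translates of this orbit, each of which is a $\Gamma_1$-orbit with the same value of $\bar\nu_{s_1}$.

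Let $\HH$ be the union of a non-empty set of the $\HH_j$. Applying Proposition~\ref{prop:union} to the group $\Gamma_1$, we obtain
\[
\bar\nu_{s_0}(\HH)\le4n\,2^{n/50}\,\theta^{(n-3)/2}\le4n\,\theta^{-3/2}(4/5)^{n/50}.
\]
Hence $\HH$ is sparse for large $n$. Proposition~\ref{prop:criterion}, applied to $\Gamma$, gives $\chi_\HH\ne0$. Thus $\chi_{\HH_1},\dots,\chi_{\HH_J}$ are linearly independent.

Suppose now that $\Gamma=\Gamma_1$. We put $Y:=\lceil(n/200)D^{1/2d}\rceil$. For large $n$, we have $4Y\le(n/49)D^{1/2d}$. Some translate of the cube $[0,Y]^d$ contains at least $Y^d/\sqrt D\ge(n/200)^d$ elements of $\OO$. Subtracting one of them and adding $3Y$, we find $\lceil(n/200)^d\rceil$ elements $a\in\OO$ whose conjugates all lie in $[2Y,4Y]$.

These elements generate distinct ideals. Indeed, if a unit $u$ has all its conjugates in $[1/2,2]$, then $|\Nm(u-1)|<1$, and hence $u=1$. Let $\MM$ be the set of the elements $am_0$. By~\eqref{eq:eps}, we have
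\[
\sum_{m\in\MM}E(m)\le(n\varepsilon_n)^d\le1/2 .
\]
Corollary~\ref{cor:independent} now gives the second assertion.
\end{proof}

\subsection{Finiteness}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We may assume that $n_0\ge400$. Let $\Gamma$ be a congruence group with $r_2(\Gamma)\le r$. Then $n\le50r$ and $\rho\le r$. The pro-$2$ completion of $\Gamma$ is generated by $r$ elements, and that of $\Gamma_1$ is an open subgroup of index $2^\rho$ in it. Schreier's inequality gives $r_2(\Gamma_1)\le r':=2^rr$. Since $\Gamma_1$ is a congruence group, Theorem~\ref{thm:general} yields $2^d\le r'$. Thus $n$ and $d$ are bounded.

The set $\MM=\{m_0,2m_0,\dots,(r'+1)m_0\}$ cannot satisfy the inequality of Corollary~\ref{cor:independent} for $\Gamma_1$. Hence
\[
\frac12<(r'+1)^{1+d(n-1)/2}\,B_n^{\,d}\,D^{-(n-1)/4}(\Nm\fv)^{-1/2}.
\]
Therefore $D$ and $\Nm\fv$ are bounded, and there are finitely many possibilities for $k$ and $\fv$.

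Multiplying the form by a totally positive element changes neither $\fv$ nor $\Gamma$. So we may assume that $\fn$ belongs to a fixed set of representatives of the narrow class group. Then $L_\fp$ is unimodular outside a fixed finite set of primes. This leaves finitely many possibilities for the determinant and the Hasse invariants of $V$. By the Hasse--Minkowski theorem, there are finitely many spaces $V$, and $V$ determines the commensurability class.
\end{proof}

\section{The unimodular lattices}\label{sec:unimodular}

Let $L$ be a unimodular $\Z$-lattice of signature $(n,1)$, even or odd, and let $\Gamma:=\OG(L)/\{\pm1\}$. For $j\ge1$, let $\HH_j$ be the set of hyperplanes orthogonal to primitive vectors of norm $2j$. It is non-empty, because $L$ contains a hyperbolic plane, and it consists of finitely many orbits~\cite{BHC}. We put $\chi_j:=\chi_{\HH_j}$.

\begin{theorem}\label{thm:unimodular}
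Suppose that $n\ge n_0$, and put $J:=\lceil n/50\rceil$. Then
\[
(\chi_1,\dots,\chi_J)\colon\Gamma\to(\Z/2)^J
\]
is surjective. The kernel $K$ of any non-trivial linear combination of $\chi_1,\dots,\chi_J$ is a non-congruence subgroup of index $2$ with $\lambda_1(K)\le\eta_n$.
\end{theorem}

\begin{proof}
The lattice $L$ itself satisfies Lemma~\ref{lem:lattice}, with $\fn=\fv=\Z$. We can take $m_0=1$, and every primitive vector $v$ satisfies $\intf{v,L}=\Z$. The families $\HH_j$ are disjoint. By Proposition~\ref{prop:mean} and~\eqref{eq:eps}, the union $\HH$ of a non-empty subset of $\{\HH_1,\dots,\HH_J\}$ satisfies $\bar\nu_{s_0}(\HH)\le n\varepsilon_n\le1/2$.

We apply Proposition~\ref{prop:criterion} to $K=\ker\chi_\HH$ and obtain $\lambda_1(K)\le\eta_n$. By Theorem~\ref{thm:BS}, the group $K$ is not a congruence group. In particular $K\ne\Gamma$, so the $\chi_j$ are linearly independent.
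\end{proof}

Since $\OG(n,1;\Z)$ is finitely generated, its abelianization has finite $2$-rank for each $n$. Corollary~\ref{cor:On1} follows.

\end{document}
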